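\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{exam}{Example}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cD{\mathcal{D}}
\def\sg{\varsigma}

\begin{document}
\allowdisplaybreaks
\title{\Large\bf The last survivor of a killed branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact asymptotics of the extinction time $H$ of a non-arithmetic branching random walk killed below a barrier moving at the critical speed. We prove that $\P(H\ge n)\sim Ce^{-an^{1/3}}$, with explicit constants, and that the consistent maximal displacement minus $an^{1/3}$ converges in law. Results of this precision were known for branching Brownian motion. For spread-out displacements, a Williams decomposition along the last survivor gives the asymptotics of $\P(H=n)$ and the scaling limit of that individual's ancestral line. We also obtain the exact near-critical survival probability, and a necessary and sufficient condition for survival above a curved barrier. The latter decides the critical case left open by Jaffuel.
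\end{abstract}

\section{Introduction}

Consider a supercritical branching random walk on the line, normalized so that its rightmost particle has speed zero, and kill every particle that falls below the origin. The population dies out almost surely. We write $H$ for its last non-empty generation. This paper is about the law of $H$ and the ancestral line of the last survivor.

The question goes back to Kesten \cite{Kes}, who showed that for branching Brownian motion the probability of surviving until time $t$ is $\exp\{-ct^{1/3}+O(\log^2t)\}$. Berestycki, Berestycki and Schweinsberg \cite{BBS2} found this probability up to a constant factor, Roberts \cite{Rob} proved a corresponding tightness result, and Maillard and Schweinsberg \cite{MS} obtained the exact asymptotics.

For branching random walks, to our knowledge, only the leading term of the exponent was known. A\"{\i}d\'ekon and Jaffuel \cite{AJ} proved that $\log\P(H\ge n)\sim-an^{1/3}$. Let $L_n$ be the consistent maximal displacement, that is, the least depth at which the barrier can be placed if generation $n$ is to be non-empty. Fang and Zeitouni \cite{FZ} and Faraud, Hu and Shi \cite{FHS} proved that $L_n\sim an^{1/3}$; see also \cite{Mal}, and see \cite{SR} for the different regime of heavy-tailed displacements. Even the tightness of $L_n-an^{1/3}$ has remained open. The Brownian proofs use exact formulas for Brownian motion in an interval. The small deviation estimates that replace them for random walks lose a factor $e^{o(n^{1/3})}$.

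Our aim is to close this gap. Theorem \ref{t:tail} gives an equivalent of $\P(H\ge n)$, and Corollary \ref{c:cmd} gives the limit law of $L_n-an^{1/3}$. Theorem \ref{t:local} gives an equivalent of $\P(H=n)$, which we have not seen even in the Brownian case. The arithmetic case is not treated.

We use an idea of Ren, Song and Zhang \cite{RSZ}, who decomposed a superprocess along its last survivor, following \cite{AD,DH}. The distribution function of the extinction time solves a nonlinear equation. Its time derivative is therefore a positive solution of the linearized equation, and the associated Doob transform is the motion of the last survivor. For Galton--Watson trees without motion, such a decomposition appears in \cite{GK}. In our setting the transformed walk, or spine, diffuses in a slowly shrinking strip, and its smoothing effect turns tail asymptotics into local ones. The tail itself is obtained from a subsolution and a supersolution. Their one free parameter is fixed by averaging the error against the equilibrium law of the spine. The sine-shaped profile of these functions was predicted in \cite{BD,DS}, and comparison with such profiles was used in \cite{MMQ,BG}. The new point is to match the profile to a boundary layer at each end of the strip, accurately enough to locate the front within $o(1)$.

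The same functions settle two companion problems. If the barrier recedes at a small speed $\epsilon$, the process survives with a probability $\rho_\epsilon>0$. Gantert, Hu and Shi \cite{GHS} found the leading term of $\log\rho_\epsilon$, answering a question of Pemantle \cite{Pem}. B\'erard and Gou\'er\'e \cite{BG} reduced the error to $O(|\log\epsilon|)$ for binary branching with bounded steps. Theorem \ref{t:near} gives an equivalent of $\rho_\epsilon$, as was done for branching Brownian motion in \cite{BBS1}. If instead the barrier is $-\alpha n^{1/3}$, Jaffuel \cite{Jaf} found the critical value of $\alpha$ but not the behavior at that value; the Brownian case was decided in \cite{Rob}. Theorem \ref{t:test} is an exact test for a class of barriers containing these.

\section{Preliminary}

\subsection{Killed branching random walks and assumptions}

Let $(\xi_1,\dots,\xi_N)$ be a random finite sequence of real numbers, where $N=0$ is allowed. Under $\P_x$ we start with one particle at $x$. A particle $v$ at $X_v$ has children at $X_v+\xi_1,\dots,X_v+\xi_N$, with an independent copy of the sequence for each $v$. We write $|v|$ for the generation of $v$ and $v_k$ for its ancestor in generation $k$. The following are assumed throughout.

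\begin{itemize}
\item[{\bf(H1)}] $\E\sum_ie^{\xi_i}=1$, $\E\sum_i\xi_ie^{\xi_i}=0$ and $\sigma^2:=\E\sum_i\xi_i^2e^{\xi_i}>0$. There is no $h>0$ such that almost surely all the $\xi_i$ lie in $h\mathbb Z$.
\item[{\bf(H2)}] For some $\gamma\in(0,1]$, the variable $\Xi:=\sum_i(1+e^{\xi_i})$ satisfies $\E\,\Xi^{1+\gamma}<\infty$.
\end{itemize}

The normalization in {\bf(H1)} is the usual boundary case; see Section \ref{s:ex}. The letters $C$ and $\kappa$ denote positive constants that may change from line to line.

A particle $v$ is \emph{alive} if $X_{v_k}\ge0$ for all $k\le|v|$. Put $H:=\sup\{|v|:v\mbox{ is alive}\}$, with $\sup\emptyset=-1$, and
$$u_n(x):=\P_x(H\ge n),\qquad w_n(x):=u_n(x)-u_{n+1}(x)=\P_x(H=n).$$
For Borel $f:\R\to[0,1]$ and $\beta\ge0$, define
$$\cF f(x):=1-\E\prod_i\big(1-f(x+\xi_i)\big),\qquad \cL f(x):=\E\sum_if(x+\xi_i),\qquad \cQ:=\cL-\cF,$$
and $T_\beta f(x):=\mathbf 1_{\{x\ge0\}}\cF f(x+\beta)$. The operator $T_\beta$ preserves order. We have $u_0=\mathbf 1_{[0,\infty)}$ and $u_{n+1}=T_0u_n$.

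On $[0,1]^N$, the function $\sum t_i-1+\prod(1-t_i)$ has partial derivatives in $[0,1]$ and is at most $(\sum t_i)^{1+\gamma}$. Hence
\begin{equation}\label{e:Q}
0\le\cQ f(x)\le\E\Big(\sum_if(x+\xi_i)\Big)^{1+\gamma},\qquad \cQ f_1-\cQ f_2\le\cL\big((f_1-f_2)^+\big).
\end{equation}

\subsection{The associated random walk and the critical wave}

Let $S$ be a random variable with law $\Pi f(S)=\E\sum_ie^{\xi_i}f(\xi_i)$. It is centered and non-arithmetic, has variance $\sigma^2$, and satisfies $\Pi e^{\gamma|S|}<\infty$. Put $\mu_3:=\Pi S^3$. Under $\Pi_x$, let $(S_k)$ be the random walk with step $S$ started at $x$. The many-to-one formula \cite{Shi} reads
\begin{equation}\label{e:mto}
\E_x\sum_{|v|=n}\Gamma(X_{v_0},\dots,X_{v_n})=e^x\,\Pi_x\big[e^{-S_n}\Gamma(S_0,\dots,S_n)\big].
\end{equation}
Let $\tau:=\min\{k:S_k<0\}$. By \eqref{e:mto}, $u_n(x)\le e^x\Pi_x(\tau>n)\to0$. Since $u_n$ is nondecreasing, the convergence is locally uniform.

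Put $R(x):=x-\Pi_xS_\tau$ for $x\ge0$ and $R(x):=0$ for $x<0$. This is a multiple of the renewal function of the strict descending ladder heights. It is nondecreasing and right-continuous, and $R(x)\ge x$. Also $\Pi R(x+S)\ge R(x)$, with equality for $x\ge0$. By optional stopping and the renewal theorem \cite[Chapters XI and XII]{Fel}, there is a constant $c_0$ such that
\begin{equation}\label{e:R}
\lim_{k\to\infty}\Pi_x[S_k;\tau>k]=R(x)\quad(x\ge0),\qquad \lim_{x\to\infty}(R(x)-x)=c_0.
\end{equation}

Under $\P_0$, the derivative martingale $\sum_{|v|=n}(-X_v)e^{X_v}$ converges almost surely to a finite limit $D\ge0$. The limit is positive almost surely on the event that the unkilled tree is infinite. Moreover $D=\sum_ie^{\xi_i}D_i$, where the $D_i$ are independent copies of $D$; see \cite{BK,Shi}. Thus
$$\varphi(x):=1-\E_0\exp\{-e^xD\}$$
satisfies $\cF\varphi=\varphi$. Buraczewski, Iksanov and Mallein \cite{BIM} proved that
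\begin{equation}\label{e:BIM}
\E_0[D;D\le t]-\log t\quad\mbox{has a finite limit as }t\to\infty.
\end{equation}
Their hypotheses are {\bf(H1)} and logarithmic moment conditions that follow from {\bf(H2)}. Put
$$\Phi(y):=e^y\varphi(-y)\le e^y,\qquad \nu(y):=e^y\cQ\varphi(-y).$$

\begin{lemma}\label{l:wave}
The derivative $\Phi'$ is bounded. As $y\to\infty$, $\Phi'(y)\to1$ and $\Phi(y)-y$ has a finite limit $c_1$. Moreover,
$$\Pi\Phi(y-S)-\Phi(y)=\nu(y),\qquad 0\le\nu(y)\le Ce^{-\kappa y}.$$
\end{lemma}
\textbf{Proof:}
Let $k(t)=(1-e^{-t})/t$. Then $-k'$ is a probability density on $(0,\infty)$, and
$$\Phi(y)=\int_0^\infty-k'(t)\,\E_0[D;D\le te^y]\,dt.$$
For $y\ge0$, \eqref{e:BIM} gives $|\E_0[D;D\le te^y]-y|\le C+|\log t|$. So $c_1$ exists by dominated convergence.

With $t=e^{-y}D$, we have $\Phi'(y)=e^y\E_0[e^{-t}(e^t-1-t)]$ and $\Phi''(y)=\Phi'(y)-e^y\E_0[t^2e^{-t}]$. Hence $|\Phi''|\le\Phi'$, and therefore $\Phi'(y)\le e(\Phi(y+1)-\Phi(y))$. Thus $\Phi'$ and $\Phi''$ are bounded, and the convergence of $\Phi(y)-y$ forces $\Phi'(y)\to1$.

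The identity for $\nu$ is $\cL\varphi-\varphi=\cQ\varphi$, rewritten by \eqref{e:mto}. Finally, choose $\theta<1$ with $\theta(1+\gamma)>1$. Since $\varphi(x)\le Ce^{\theta x}$ on $\R$, \eqref{e:Q} and {\bf(H2)} give $\nu(y)\le Ce^{y-\theta(1+\gamma)y}$.
\hfill$\Box$

\section{Main results}

Set
$$A:=\frac{\pi^2\sigma^2}2,\qquad a:=(3A)^{1/3},\qquad \ell_n:=an^{1/3}+\frac34-c_0-c_1.$$

\begin{thrm}\label{t:tail}
For every $x\ge0$ and $y\in\R$, as $n\to\infty$,
$$\P_x(H\ge n)\sim R(x)e^{x-\ell_n},\qquad \P_{\ell_n+y}(H\ge n)\to\varphi(y).$$
\end{thrm}

Let $L_n:=\min_{|v|=n}\max_{k\le n}(-X_{v_k})$, with $\min\emptyset=\infty$.

\begin{cor}\label{c:cmd}
For every $y\in\R$,
$$\lim_{n\to\infty}\P_0(L_n\le\ell_n+y)=1-\E_0\exp\{-e^yD\}.$$
In particular, given that the unkilled tree is infinite, $L_n-an^{1/3}$ converges in law.
\end{cor}
\textbf{Proof:}
We have $\P_0(L_n\le x)=u_n(x)$, which gives the limit. As $y\to\infty$, this limit tends to the probability that the tree is infinite. On a finite tree, $L_n=\infty$ for large $n$.
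\hfill$\Box$

\smallskip

We turn to the last survivor. On $\{H=n\}$, let $Z_0,\dots,Z_n$ be the positions along the ancestral line of the lexicographically first particle alive in generation $n$. We call $Z$ the spine.

For $x\ge0$, define $\chi_m(x,\cdot)$ by
$$\Pi_x\big[\chi_m(x,S_1)f(S_1)\big]=\E\sum_ie^{\xi_i}f(x+\xi_i)\prod_{j<i}\big(1-u_m(x+\xi_j)\big)\prod_{j>i}\big(1-u_{m+1}(x+\xi_j)\big).$$
We choose a jointly measurable version with values in $[0,1]$, and put $\chi_m(x,\cdot)=0$ for $x<0$. Let $W_m(x):=e^{-x}w_m(x)$ and
$$Y^n_k:=W_{n-k}(S_k)\prod_{j<k}\chi_{n-j-1}(S_j,S_{j+1}),\qquad 0\le k\le n.$$
The next lemma is the discrete counterpart of the description of the spine in \cite{RSZ}.

\begin{lemma}\label{l:spine}
Under $\Pi_x$, $(Y^n_k)_{k\le n}$ is a martingale. For bounded Borel $\Gamma$,
$$\E_x\big[\Gamma(Z_0,\dots,Z_k);H=n\big]=e^x\,\Pi_x\big[\Gamma(S_0,\dots,S_k)Y^n_k\big].$$
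In particular, given $H=n$, the spine is a time-inhomogeneous Markov chain.
\end{lemma}

The following assumption is used only in Theorem \ref{t:local}.

\begin{itemize}
\item[{\bf(H3)}] For some $k$, the law of $S_k$ has a non-zero absolutely continuous part.
\end{itemize}

\begin{thrm}\label{t:local}
Assume {\bf(H3)} and fix $x\ge0$. Then
$$\P_x(H=n)\sim\frac a3\,n^{-2/3}R(x)e^{x-\ell_n}.$$
Under $\P_x(\cdot\,|H=n)$, the process $(\ell_n^{-1}Z_{\lfloor t\ell_n^2\rfloor})_{t\ge0}$ converges in law, locally uniformly in $t$, to the diffusion on $(0,1)$ with generator $\frac{\sigma^2}2\partial_z^2+\sigma^2\pi\cot(\pi z)\partial_z$ started from $0$.
\end{thrm}

The limit is Brownian motion conditioned to stay in $(0,1)$. Its equilibrium density is $2\sin^2(\pi z)$.

Now let $b$ be a nondecreasing function on $[0,\infty)$ with $b(0)=0$. We say that the process \emph{survives above $-b$} if some infinite line of descent satisfies $X_{v_n}\ge-b(n)$ for all $n$. Let $\rho_\epsilon(x)$ be the $\P_x$-probability of this event when $b(t)=\epsilon t$.

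\begin{thrm}\label{t:near}
Let $\ell(\epsilon):=\pi\sigma/\sqrt{2\epsilon}-c_0-c_1$. For every $x\ge0$ and $y\in\R$, as $\epsilon\downarrow0$,
$$\rho_\epsilon(x)\sim R(x)e^{x-\ell(\epsilon)},\qquad \rho_\epsilon(\ell(\epsilon)+y)\to\varphi(y).$$
\end{thrm}

\begin{thrm}\label{t:test}
Suppose that $b$ is continuously differentiable for large $t$ and that $b'(t)=O(t^{-2/3})$. Let $x\ge0$. The process survives above $-b$ with positive $\P_x$-probability if and only if
\begin{equation}\label{e:ode}
\lambda'(t)=b'(t)-\frac{A}{\lambda(t)^2}
\end{equation}
has a positive solution on some half-line $[t_0,\infty)$.
\end{thrm}

\begin{cor}\label{c:jaf}
For $b(t)=\alpha t^{1/3}$, survival has positive probability if and only if $\alpha\ge a_c:=\frac32(3\pi^2\sigma^2)^{1/3}$.
\end{cor}
\textbf{Proof:}
In terms of $h=t^{-1/3}\lambda$, equation \eqref{e:ode} reads $3th'=\alpha-h-3A/h^2$. The minimum of $h+3A/h^2$ over $h>0$ is $a_c$. If $\alpha\ge a_c$, there is a constant positive solution. If $\alpha<a_c$, then $3th'\le\alpha-a_c<0$, and no solution stays positive.
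\hfill$\Box$

\smallskip

The cases $\alpha\ne a_c$ are due to Jaffuel \cite{Jaf}.

\section{Proofs of Main Results}

\subsection{Subsolutions and supersolutions}

Let $G(x):=\max\{M-e^{-\gamma x/2},1\}$ with $M>1$. Then
$$G(x)\le M-e^{-\gamma x/2}+\frac{e^{-\gamma x}}{M-1},$$
while $\Pi e^{\pm\gamma S/2}>1$ by Jensen's inequality. We can therefore fix $M$ so large that
\begin{equation}\label{e:G}
\Pi G(x\pm S)-G(x)\le-\kappa e^{-\gamma x/2},\qquad x\ge-1.
\end{equation}

Choose a sign $\sg\in\{+1,-1\}$ and numbers $\eta\in(0,1)$, $\Lambda>0$ and $p_0\ge0$. Put $K:=\log(1/\eta)$. In this subsection, constants may depend on these choices. The sign $+1$ will give a supersolution and the sign $-1$ a subsolution.

The two boundary layers are
$$r_0(x):=\frac1\eta\int_0^\eta R(x+\sg t)\,dt+\sg\eta G(x),\qquad r_1(y):=\Phi(y)+2\sg\eta G(y+K).$$
Write $r_j(x)=x+a_j+B_j(x)$, where
$$a_0:=c_0+\sg\eta(M+\tfrac12),\qquad a_1:=c_1+2\sg\eta M.$$
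By \eqref{e:R} and Lemma \ref{l:wave}, $B_0$ and $B_1$ are Lipschitz on $\R$, and they tend to $0$ at $+\infty$ together with their almost everywhere derivatives. Since $S$ is centered, \eqref{e:G}, the properties of $R$ and Lemma \ref{l:wave} give
\begin{align}
\sg\big(\Pi B_0(x+S)-B_0(x)\big)&\le-\kappa e^{-\gamma x/2},&&x\ge0,\label{e:B0}\\
\sg\big(\Pi B_1(y-S)-\nu(y)-B_1(y)\big)&\le-\kappa e^{-\gamma y/2},&&y\ge-K-1.\label{e:B1}
\end{align}

Next we build the interior profile. Put $s(z):=\pi^{-1}\sin(\pi z)$ and
\begin{equation}\label{e:d}
d:=-a_0-a_1+\frac{3(A-p_0)}{4A}-\frac{2\sg\Lambda}A.
\end{equation}
For a smooth function $g$ and $p\in\R$, let
$$\cD_pg:=\frac{\sigma^2}2g''+Ag+2Ad\,s+\Big(p-\frac{\pi^2\mu_3}6\Big)s'-(A-p)(s-zs').$$
Let $g$ solve $\cD_{p_0}g=-\sg\Lambda$ on $[-1,2]$ with $g(0)=a_0$ and $g'(0)=0$. Extend it to a smooth function on $\R$ with compact support. Integration by parts gives
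$$-4\sg\Lambda=2\pi\int_0^1\cD_{p_0}g(z)\sin(\pi z)\,dz=2A\big(g(0)+g(1)\big)+2Ad-\tfrac32(A-p_0).$$
So the choice \eqref{e:d} ensures that $g(1)=a_1$. Up to a constant factor, this integral is the mean of the relative error $\cD_{p_0}g/s$ under the density $2\sin^2(\pi z)$. Since $|s+(1-z)s'|\le2$ on $[0,1]$,
\begin{equation}\label{e:slack}
\sg\,\cD_pg\le-\Lambda/2\quad\mbox{on }[0,1]\qquad\mbox{whenever }|p-p_0|\le\Lambda/4.
\end{equation}

For $\ell>0$ and $x\in\R$, define
$$I_\ell(x):=\ell s(x/\ell)+g(x/\ell),\qquad F_\ell(x):=I_\ell(x)+B_0(x)+B_1(\ell-x).$$
For $0\le x\le\ell+K$, let
$$U_\ell(x):=\min\big\{1,\,e^{x-\ell}F_\ell(x)^+\big\}.$$
Put $U_\ell(x):=0$ for $x<0$ and $U_\ell(x):=(1+\sg)/2$ for $x>\ell+K$. We write $U^\pm_\ell$ and $d^\pm$ when the sign must be shown.

We have $|F_\ell(x)|\le C(\ell+|x|)$. As $\ell\to\infty$, Taylor's formula gives, uniformly in the stated ranges,
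\begin{equation}\label{e:shape}
\begin{aligned}
F_\ell(x)&=r_0(x)+o(1),&&|x|\le\sqrt\ell,\\
F_\ell(\ell-y)&=r_1(y)+o(1),&&|y|\le\sqrt\ell,\\
F_\ell(x)&=\ell s(x/\ell)+O(1),&&0\le x\le\ell.
\end{aligned}
\end{equation}

\begin{lemma}\label{l:shape}
For all large $\ell$:
\begin{enumerate}
\item[(a)] $U_\ell(x)\le C\ell e^{x-\ell}$ on $\R$, and $\inf_{x\ge0}U^+_\ell(x)>0$;
\item[(b)] $\sg U_\ell(x)\ge\sg\varphi(x-\ell)$ for $x\ge\ell-\sqrt\ell$;
\item[(c)] $\sg e^{\ell-x}U_\ell(x)\le\sg F_\ell(x)$ for $-\sqrt\ell\le x\le\ell+\sqrt\ell$.
\end{enumerate}
\end{lemma}
\textbf{Proof:}
The upper bound in (a) is immediate. We have $\sg(r_1-\Phi)\ge2\eta$, so (b) follows from \eqref{e:shape}.

Let $\sg=+1$. Then $r_0\ge\eta$ and $r_1\ge2\eta$. By \eqref{e:shape}, $F_\ell\ge\eta/2$ on $[-\sqrt\ell,\ell+\sqrt\ell]$. This gives the rest of (a), and (c) for $x\le\ell+K$. For $\ell+K<x\le\ell+\sqrt\ell$, we have $e^{\ell-x}\le\eta\le F_\ell(x)$.

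Let $\sg=-1$. Then $r_0\le-\eta$ on $(-\infty,0)$, and $r_1(y)\le e^y-2\eta\le-\eta$ for $y\le-K$. Thus $F_\ell<0$ on $[-\sqrt\ell,0)$ and on $(\ell+K,\ell+\sqrt\ell]$. On $[0,\ell+K]$ we have $e^{x-\ell}F_\ell(x)\le1$. Indeed, $F_\ell(x)\le\Phi(\ell-x)$ for $x\ge\ell-\sqrt\ell$, and $F_\ell(x)\le C\ell$ elsewhere. This proves (c).
\hfill$\Box$

\smallskip

The main estimate is the following.

\begin{prop}\label{p:main}
There is $\ell_*$ such that, if $\ell\ge\ell_*$, $\beta\ge0$ and
\begin{equation}\label{e:hyp}
|\beta\ell^2-p_0|\le\frac\Lambda4,\qquad \Big|\ell'-\ell+\beta-\frac A{(\ell-d)^2}\Big|\le\ell^{-7/2},
\end{equation}
then $\sg\,T_\beta U_\ell\le\sg\,U_{\ell'}$ on $\R$.
\end{prop}
\textbf{Proof:}
All error terms below are uniform in $x$, $\beta$ and $\ell'$ as $\ell\to\infty$.

{\bf Step 1} We show that, for $0\le x\le\ell+K+1$,
\begin{equation}\label{e:lin}
\sg e^{\ell-x}\cF U_\ell(x)\le\sg\big(\Pi F_\ell(x+S)-\nu(\ell-x)\big)+O(\ell^{-3}).
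\end{equation}
Write $\cF=\cL-\cQ$. By \eqref{e:mto},
$$e^{\ell-x}\cL U_\ell(x)=\Pi\big[e^{\ell-x-S}U_\ell(x+S)\big].$$
On $\{|S|\le\sqrt\ell/2\}$ we use Lemma \ref{l:shape}(c). The complement contributes $O(\ell^{-3})$, by Lemma \ref{l:shape}(a) and the exponential moment of $S$. Hence
$$\sg e^{\ell-x}\cL U_\ell(x)\le\sg\,\Pi F_\ell(x+S)+O(\ell^{-3}).$$
It remains to prove that
\begin{equation}\label{e:nonlin}
\sg\big(\nu(\ell-x)-e^{\ell-x}\cQ U_\ell(x)\big)\le O(\ell^{-3}).
\end{equation}
If $x\le\ell-\sqrt\ell/2$, both terms are $O(\ell^{-3})$. For the first this is Lemma \ref{l:wave}. The second is at most $C\ell^2e^{-\gamma(\ell-x)}$, by \eqref{e:Q} and Lemma \ref{l:shape}(a).

If $x>\ell-\sqrt\ell/2$, apply the second inequality of \eqref{e:Q} to $U_\ell$ and $\varphi(\cdot-\ell)$. By Lemma \ref{l:shape}(b), these two functions are ordered in the required way on $[\ell-\sqrt\ell,\infty)$. So the left side of \eqref{e:nonlin} is at most
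$$C\,\Pi\big[\ell+|S|;\,S<-\sqrt\ell/2\big]=O(\ell^{-3}).$$

{\bf Step 2} Put $p:=\beta\ell^2$ and $\omega:=\ell'-\ell+\beta$. By \eqref{e:hyp},
$$e^\omega=1+A\ell^{-2}+2Ad\,\ell^{-3}+O(\ell^{-7/2}),\qquad \ell'-\ell=(A-p)\ell^{-2}+O(\ell^{-3}).$$
Let $0\le x\le\ell'+K$, and put $x':=x+\beta$, $y:=\ell-x'$ and $z:=x/\ell$. Then $y\ge-K-1$ and $\ell'-x=y+\omega$. Applying \eqref{e:lin} at $x'$, we get
\begin{equation}\label{e:split}
\sg\big(e^{\ell'-x}\,T_\beta U_\ell(x)-F_{\ell'}(x)\big)\le\sg(J+J_0+J_1)+O(\ell^{-3}),
\end{equation}
where
\begin{align*}
J&:=e^\omega\,\Pi I_\ell(x'+S)-I_{\ell'}(x),\\
J_0&:=e^\omega\,\Pi B_0(x'+S)-B_0(x),\\
J_1&:=e^\omega\big(\Pi B_1(y-S)-\nu(y)\big)-B_1(y+\omega).
\end{align*}

The fourth derivative of $I_\ell$ is $O(\ell^{-3})$ on $\R$. With $s$, $g$ and their derivatives evaluated at $z$, Taylor's formula gives
\begin{align*}
\Pi I_\ell(x'+S)&=\ell s+g+\frac{\sigma^2s''}{2\ell}+\frac1{\ell^2}\Big(ps'+\frac{\sigma^2}2g''+\frac{\mu_3}6s'''\Big)+O(\ell^{-3}),\\
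I_{\ell'}(x)&=\ell s+g+\frac{A-p}{\ell^2}(s-zs')+O(\ell^{-3}).
\end{align*}
Since $s''=-\pi^2s$, the terms of order $\ell^{-1}$ in $J$ cancel, and $J=\ell^{-2}(\cD_pg(z)+o(1))$. As $0\le z\le1+O(\ell^{-1})$, \eqref{e:slack} yields
$$\sg J\le\ell^{-2}\big(-\Lambda/2+o(1)\big).$$

Let $m_j(x)$ be the essential supremum of $|B_j|+|B_j'|$ on $[x-1,x+1]$. It is bounded for $x\ge-K-1$ and tends to $0$ at $+\infty$. By \eqref{e:B0} and \eqref{e:B1},
$$\sg J_0\le-\kappa e^{-\gamma x'/2}+C\ell^{-2}m_0(x'),\qquad \sg J_1\le-\kappa e^{-\gamma y/2}+C\ell^{-2}m_1(y).$$
The first bound is negative if $x'\le\log\ell$, and is at most $o(\ell^{-2})$ if $x'>\log\ell$. The same holds for the second bound with $y$ in place of $x'$.

The right side of \eqref{e:split} is therefore negative for large $\ell$. Since $T_\beta U_\ell$ takes values in $[0,1]$, this proves the proposition on $[0,\ell'+K]$. Outside this interval it is trivial.
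\hfill$\Box$

\subsection{The tail of the extinction time}

The next lemma recovers $R$ from the subsolution, including at the jumps of $R$.

\begin{lemma}\label{l:fixed}
For $x\ge0$,
$$\liminf_{k\to\infty}\ \liminf_{\ell\to\infty,\ \beta\to0}\ e^{\ell}\,T_\beta^kU^-_\ell(x)\ge e^xR(x),$$
where $\beta$ ranges over $[0,\infty)$.
\end{lemma}
\textbf{Proof:}
Let $\mathcal A_k$ be the finite set of particles alive in generation $k$. Since $\beta\ge0$,
$$T_\beta^kU^-_\ell(x)\ge\E_x\Big[1-\exp\Big\{-\sum_{v\in\mathcal A_k}U^-_\ell(X_v+k\beta)\Big\}\Big].$$
By \eqref{e:shape}, $e^\ell U^-_\ell(X_v+k\beta)\to e^{X_v}r_0(X_v)^+$. Also $r_0(y)\ge y-C$ for $y\ge0$. By Fatou's lemma and \eqref{e:mto}, the inner lower limit is at least $e^x\Pi_x[S_k-C;\tau>k]$. Now use \eqref{e:R}.
\hfill$\Box$

\bigskip

\noindent\textbf{Proof of Theorem \ref{t:tail}:}
Take $p_0=0$ and $\Lambda=\eta$. Then $d^\pm=\frac34-c_0-c_1+O(\eta)$. Here and in the rest of this proof, the constant in $O(\eta)$ does not depend on $\eta$.

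Put $\ell_n^\pm:=an^{1/3}+d^\pm$. Since $a^3=3A$,
$$\ell^\pm_{n+1}-\ell^\pm_n=A(\ell^\pm_n-d^\pm)^{-2}+O(n^{-5/3}).$$
Hence Proposition \ref{p:main} applies with $\beta=0$, $\ell=\ell_n^\pm$ and $\ell'=\ell_{n+1}^\pm$ for all $n\ge n_0$, say.

Clearly $U^-_{\ell^-_{n_0}}\le u_0$. The function $U^+_{\ell^+_{n_0}}$ is bounded away from zero on $[0,\infty)$ and equals $1$ near $+\infty$. Since $u_n\to0$ locally uniformly, $u_{n_1}\le U^+_{\ell^+_{n_0}}$ for some $n_1$. By induction,
\begin{equation}\label{e:sand}
U^-_{\ell^-_{n+n_0}}\le u_n\le U^+_{\ell^+_{n+n_0-n_1}},\qquad n\ge n_1.
\end{equation}
Both subscripts equal $\ell_n+O(\eta)+o(1)$.

Fix $y$, and take $\eta$ so small that $K$ is much larger than $y$. Since $r_1=\Phi+O(\eta)$, \eqref{e:shape} and \eqref{e:sand} give $u_n(\ell_n+y)=\varphi(y)+O(\eta)+o(1)$. Letting $\eta\to0$ proves the second assertion.

Fix $x\ge0$. The upper bound in \eqref{e:sand} gives
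$$\limsup_{n\to\infty}e^{\ell_n-x}u_n(x)\le e^{O(\eta)}\big(R(x+\eta)+\eta M\big).$$
Since $u_n=T_0^ku_{n-k}$, the lower bound in \eqref{e:sand} and Lemma \ref{l:fixed} give
$$\liminf_{n\to\infty}e^{\ell_n-x}u_n(x)\ge e^{O(\eta)}R(x).$$
Let $\eta\to0$ and use the right-continuity of $R$.
\hfill$\Box$

\bigskip

We record two further consequences of \eqref{e:sand}, \eqref{e:shape} and Lemma \ref{l:shape}(a). For large $n$,
\begin{equation}\label{e:glob}
u_n(x)\le C\ell_ne^{x-\ell_n},\qquad x\in\R.
\end{equation}
Also, locally uniformly in $z\in(0,1)$,
\begin{equation}\label{e:bulk}
\ell_n^{-1}e^{\ell_n-z\ell_n}u_n(z\ell_n)\to s(z).
\end{equation}

\subsection{The last survivor}

\noindent\textbf{Proof of Lemma \ref{l:spine}:}
Let $x\ge0$. The event that $H=m+1$ and the spine passes through the $i$th child is the intersection of three events. The killed family of that child has height $m$, the families of the earlier children have height less than $m$, and those of the later children have height at most $m$. Given the first generation, these families are independent. Therefore
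$$\E_x[f(Z_1);H=m+1]=e^x\,\Pi_x\big[\chi_m(x,S_1)W_m(S_1)f(S_1)\big].$$
Taking $f=1$ gives $W_{m+1}(x)=\Pi_x[\chi_m(x,S_1)W_m(S_1)]$, which also holds for $x<0$. This is the martingale property. On the above event, the rest of the spine is the spine of the $i$th family, and that family is conditioned only to have height $m$. The formula of the lemma follows by induction on $k$.
\hfill$\Box$

\bigskip

\noindent\textbf{Proof of Theorem \ref{t:local}:}
Write $\ell=\ell_n$. For fixed $t$, uniformly in $0\le j\le t\ell^2$,
\begin{equation}\label{e:drift}
\ell-\ell_{n-j}=Aj/\ell^2+o(1).
\end{equation}
By \eqref{e:glob} and {\bf(H2)}, for $x\ge0$ and large $m$,
$$1-\Pi_x\chi_m(x,S_1)\le\E\Big[\sum_ie^{\xi_i}\Big(\sum_ju_m(x+\xi_j)\Big)^\gamma\Big]\le C\big(\ell_me^{x-\ell_m}\big)^\gamma.$$
Consequently, fix $t,\delta>0$ and let $\tau_*\le t\ell^2$ be a stopping time such that $0\le S_j\le(1-\delta)\ell$ for $j<\tau_*$. Then
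\begin{equation}\label{e:kill}
\Pi_x\Big[1-\prod_{j<\tau_*}\chi_{n-j-1}(S_j,S_{j+1})\Big]\le Ce^{-\kappa\ell}.
\end{equation}
We also use Prokhorov's theorem \cite[Section 4.4]{IL}: under {\bf(H3)}, the total variation distance between the law of $S_j-S_0$ and $\mathcal N(0,\sigma^2j)$ tends to $0$.

{\bf Step 1} We show that $M_n:=\ell_ne^{\ell_n}\sup_xW_n(x)$ is bounded. Each $M_n$ is finite. The sum of $w_{n-j}$ over $\ell^2\le j\le2\ell^2$ is at most $u_{n-\lfloor2\ell^2\rfloor}$. By \eqref{e:glob}, \eqref{e:drift} and the bound $u\le1$,
$$\sum_{\ell^2\le j\le2\ell^2}\int W_{n-j}(x)\,dx\le C\ell^2e^{-\ell}.$$
So $\int W_{n-j}\le Ce^{-\ell}$ for some $j$ in this range. For this $j$, Lemma \ref{l:spine} and Prokhorov's theorem give
$$W_n(x)\le\Pi_xW_{n-j}(S_j)\le C\ell^{-1}e^{-\ell}+o(1)\sup W_{n-j}.$$
Thus $M_n\le C+o(1)M_{n-j}$, and boundedness follows by induction. In particular,
\begin{equation}\label{e:sup}
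\ell e^\ell W_{n-j}\le C\quad\mbox{on }\R,\qquad 0\le j\le2\ell^2.
\end{equation}

{\bf Step 2} We show that, locally uniformly in $z\in(0,1)$,
\begin{equation}\label{e:Wbulk}
\ell e^\ell W_n(z\ell)\to As(z).
\end{equation}
Let $z\in[\delta_0,1-\delta_0]$ and $\delta\in(0,1/2)$. Let $\mathcal J$ be the set of integers in $[\delta\ell^2,(\delta+\delta^2)\ell^2]$. By Kolmogorov's inequality, the walk moves a distance $\delta_0\ell/2$ before time $2\delta\ell^2$ with probability $O(\delta)$. Hence the martingale property, \eqref{e:kill} and \eqref{e:sup} give, for $j\in\mathcal J$,
$$\ell e^\ell W_n(z\ell)=\ell e^\ell\,\Pi_{z\ell}W_{n-j}(S_j)+O(\delta)+o(1).$$
The law of $S_j$ is within $O(\delta)+o(1)$ of $\mathcal N(z\ell,\sigma^2\delta\ell^2)$ in total variation. The latter law does not depend on $j$, so we may average over $j\in\mathcal J$. Let $\overline W$ be the average of the functions $W_{n-j}$, and let $\mathsf N$ be a standard normal variable. Then
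$$\ell e^\ell W_n(z\ell)=\E\big[\ell e^\ell\,\overline W\big((z+\sigma\sqrt\delta\,\mathsf N)\ell\big)\big]+O(\delta)+o(1).$$
The sum of the $w_{n-j}$ over $\mathcal J$ telescopes. By \eqref{e:bulk} and \eqref{e:drift}, locally uniformly in $z'\in(0,1)$,
$$\ell e^\ell\,\overline W(z'\ell)\to\delta^{-2}\big(e^{A(\delta+\delta^2)}-e^{A\delta}\big)s(z').$$
The left side is bounded on $\R$ by \eqref{e:sup}. Letting $n\to\infty$ and then $\delta\to0$ proves \eqref{e:Wbulk}.

{\bf Step 3} Now fix $x\ge0$ and a small $\delta>0$. The constants in $O(\cdot)$ below do not depend on $\delta$. Let $j_*:=\lfloor\sqrt\delta\,\ell^2\rfloor$, and let $\tau_*$ be the minimum of $j_*$ and the exit time of the walk from $[0,\delta\ell]$. The event that one of the first $j_*$ steps exceeds $\sqrt\ell$ in absolute value has probability at most $Ce^{-\kappa\sqrt\ell}$. By the Cauchy--Schwarz inequality, it contributes only $o(1)$ to the estimates below.

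Optional stopping gives $\Pi_xR(S_{\tau_*})=R(x)$ and $\Pi_xS_{\tau_*}=x$. Hence $\Pi_x|S_{\tau_*}|\le2R(x)$. By Wald's identity,
$$\sigma^2\Pi_x\tau_*\le\Pi_xS_{\tau_*}^2\le2R(x)(\delta\ell+\sqrt\ell)+o(1).$$
Therefore $\ell\,\Pi_x(\tau_*=j_*)=O(\sqrt\delta)$ for large $n$. Let
$$\mathcal E:=\{\tau_*<j_*,\ \delta\ell<S_{\tau_*}\le\delta\ell+\sqrt\ell\}.$$
Using $\Pi_xR(S_{\tau_*})=R(x)$ again, together with \eqref{e:R}, we get
$$\delta\ell\,\Pi_x(\mathcal E)=R(x)+O(\delta^{3/2})+o(1).$$

We have $W_n(x)=\Pi_xY^n_{\tau_*}$, and $Y^n_{\tau_*}=0$ when $S_{\tau_*}<0$. By \eqref{e:sup},
$$\ell^2e^\ell\,\Pi_x[Y^n_{\tau_*};\mathcal E^c]=O(\sqrt\delta)+o(1).$$
By \eqref{e:kill}, \eqref{e:Wbulk} and \eqref{e:drift},
$$\ell^2e^\ell\,\Pi_x[Y^n_{\tau_*};\mathcal E]=\ell\,\Pi_x(\mathcal E)\,As(\delta)\big(1+O(\sqrt\delta)\big)+o(1)=AR(x)+O(\sqrt\delta)+o(1).$$
Letting $\delta\to0$ gives $W_n(x)\sim A\ell^{-2}e^{-\ell}R(x)$. Since $A\ell^{-2}\sim\frac a3n^{-2/3}$, the first assertion follows.

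{\bf Step 4} Suppose first that the spine starts at $x_n$, where $x_n/\ell\to z\in(0,1)$. Let $\Gamma$ be a bounded continuous functional of paths on $[0,t]$ that vanishes unless the path stays in a fixed compact subset of $(0,1)$. Let $\mathsf B$ be a Brownian motion with variance $\sigma^2$ per unit time, started at $z$. By Lemma \ref{l:spine}, \eqref{e:kill}, \eqref{e:Wbulk} and Donsker's theorem, the conditional expectation of $\Gamma$ at the rescaled spine tends to
$$\E\big[\Gamma(\mathsf B)\,e^{At}s(\mathsf B_t)/s(z)\big].$$
This is the expectation of $\Gamma$ for the diffusion in the theorem, started from $z$. That diffusion never reaches $0$ or $1$, so the rescaled spine converges to it in law.

Now let $x$ be fixed. By Step 3 and Lemma \ref{l:spine}, with conditional probability $1-O(\sqrt\delta)-o(1)$ the spine leaves $[0,\delta\ell]$ before time $\sqrt\delta\,\ell^2$, at a point of $(\delta\ell,\delta\ell+\sqrt\ell]$. Apply the Markov property at that time, and then the previous paragraph with $z=\delta$. Since $0$ is an entrance boundary, the diffusion started from $\delta$ converges in law to the one started from $0$ as $\delta\to0$. The second assertion follows.
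\hfill$\Box$

\subsection{Moving barriers}

We now measure positions from the barrier. A generation during which the barrier recedes by $\beta$ then corresponds to the operator $T_\beta$. Since $S$ is centered and non-degenerate, there is $h>0$ such that
\begin{equation}\label{e:up}
\P(\xi_i\ge h\mbox{ for some }i)>0.
\end{equation}

\noindent\textbf{Proof of Theorem \ref{t:near}:}
Take $p_0=A$ and $\Lambda=\eta$, and put
$$\ell^\pm:=\sqrt{A/\epsilon}+d^\pm=\ell(\epsilon)+O(\eta).$$
For small $\epsilon$, \eqref{e:hyp} holds with $\beta=\epsilon$ and $\ell=\ell'=\ell^\pm$. Hence $T_\epsilon U^-_{\ell^-}\ge U^-_{\ell^-}$ and $T_\epsilon U^+_{\ell^+}\le U^+_{\ell^+}$. Every particle has finitely many children, so $\rho_\epsilon=\lim_nT_\epsilon^nu_0\ge U^-_{\ell^-}$.

For the upper bound, consider the product of $1-U^+_{\ell^+}(X_v+\epsilon n)$ over the particles $v$ of generation $n$ that have stayed above the barrier. It is a bounded submartingale, and it is eventually $1$ on extinction. By \eqref{e:up} and the conditional Borel--Cantelli lemma, on survival there are almost surely infinitely many generations with a particle more than $\ell^++K$ above the barrier. In such generations the product is $0$. Its limit is thus the indicator of extinction, and $1-U^+_{\ell^+}\le1-\rho_\epsilon$.

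We have shown that $U^-_{\ell^-}\le\rho_\epsilon\le U^+_{\ell^+}$. Both assertions now follow exactly as they did from \eqref{e:sand}, using $\rho_\epsilon=T_\epsilon^k\rho_\epsilon$ and Lemma \ref{l:fixed}.
\hfill$\Box$

\bigskip

\noindent\textbf{Proof of Theorem \ref{t:test}:}
Put $\beta_n:=b(n+1)-b(n)$. Let $q_n(x)$ be the probability that a particle of generation $n$, at height $x$ above the barrier, has an infinite line of descent staying above it. Then $q_n$ is nondecreasing, and
$$q_n=T_{\beta_n}q_{n+1}=\lim_{m\to\infty}T_{\beta_n}\cdots T_{\beta_m}u_0.$$
Choose $C_1>0$ with $b'(t)\le C_1t^{-2/3}$ and $b(t)\le C_1t^{1/3}$ for large $t$, and put $C_2:=2C_1+1$. Take $p_0=0$, $\eta=1/2$ and $\Lambda=32C_1C_2^2$.

Suppose that $n$ is large and that $\lambda$ solves \eqref{e:ode} on $[n,n+1]$ with $\lambda_*\le\lambda(t)\le C_2t^{1/3}$. Then $|\lambda'|\le C\lambda^{-2}$, so
$$\lambda(n)-\lambda(n+1)+\beta_n=\int_n^{n+1}\frac{A\,dt}{\lambda(t)^2}=\frac A{\lambda(n+1)^2}+O\big(\lambda(n+1)^{-5}\big).$$
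If $\lambda_*\ge|d^\pm|$, we also have $\beta_n(\lambda(n+1)+d^\pm)^2\le\Lambda/4$. We can therefore fix $\lambda_*$ so large that Proposition \ref{p:main} gives, for every such $\lambda$,
\begin{equation}\label{e:step}
T_{\beta_n}U^-_{\lambda(n+1)+d^-}\ge U^-_{\lambda(n)+d^-},\qquad T_{\beta_n}U^+_{\lambda(n+1)+d^+}\le U^+_{\lambda(n)+d^+}.
\end{equation}

\emph{Survival.} Let $\lambda$ be a positive solution on a half-line. Since $\lambda'\le b'$, we have $\lambda(t)\le C_2t^{1/3}$ for large $t$. Also $\lambda(t)\to\infty$. Indeed, $b'\to0$, so a solution lying below a given level at a sufficiently late time decreases to $0$ in finite time.

By \eqref{e:step}, $q_n\ge U^-_{\lambda(n)+d^-}$ for large $n$. By \eqref{e:shape} and monotonicity, $q_n$ is then positive on $[C_2n^{1/3},\infty)$. By \eqref{e:up}, with positive probability some line of descent makes $n$ steps of size at least $h$. For large $n$ it ends in this half-line, so $q_0(x)>0$.

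\emph{Extinction.} Suppose that there is no positive solution on a half-line. Take $t_0$ large, with $b'<A/\lambda_*^2$ on $[t_0,\infty)$. For an integer $m>t_0$, let $\lambda_m$ be the solution on $[t_0,m]$ with $\lambda_m(m)=\lambda_*$. Then $\lambda_m\ge\lambda_*$, and $|\lambda_m'|\le1$ if $\lambda_*$ was chosen large.

For each fixed $t\ge t_0$, we have $\lambda_m(t)\to\infty$ as $m\to\infty$. Otherwise, a solution started high enough at time $t$ would stay above infinitely many of the $\lambda_m$, and so would be positive on $[t,\infty)$. Let $n_m$ be the largest integer $n\in[t_0,m]$ with $\lambda_m(n)\ge2C_1n^{1/3}$. For large $m$ it exists and is less than $m$. Moreover $n_m\to\infty$, and $\lambda_m(t)\le C_2t^{1/3}$ on $[n_m,m]$.

For each $k$,
$$q_m(x)\le u_k\big(x+b(m+k)-b(m)\big).$$
Since $b'\to0$ and $u_k\to0$ locally uniformly, $q_m\to0$ locally uniformly. By Lemma \ref{l:shape}(a), $q_m\le U^+_{\lambda_*+d^+}$ for large $m$. Iterating \eqref{e:step}, we get $q_n\le U^+_\ell$ with $n=n_m$ and $\ell=\lambda_m(n)+d^+$. Hence, by Lemma \ref{l:shape}(a) and \eqref{e:mto},
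$$q_0(x)\le\E_x\sum_{|v|=n}q_n(X_v+b(n))\le C\ell e^{x+b(n)-\ell}\le Ce^xn^{1/3}e^{-C_1n^{1/3}}.$$
Letting $m\to\infty$ gives $q_0(x)=0$.
\hfill$\Box$

\section{Examples}\label{s:ex}

We first check the assumptions for some standard models, and then apply the test to a finer family of barriers.

\begin{exam}\rm
Let the displacements be $\zeta_1,\dots,\zeta_N$, and put $\psi(\theta):=\log\E\sum_ie^{\theta\zeta_i}$. Suppose that $\theta\psi'(\theta)=\psi(\theta)$ and $\psi''(\theta)>0$ for some $\theta>0$. Suppose also that $\psi(\theta+\delta)<\infty$ and $\E N^{1+\delta}<\infty$ for some $\delta>0$.

The variables $\xi_i:=\theta\zeta_i-\psi(\theta)$ satisfy the normalization in {\bf(H1)}, with $\sigma^2=\theta^2\psi''(\theta)$. For conjugate exponents $p$ and $q$, H\"older's inequality gives
$$\E\Big(\sum_ie^{\xi_i}\Big)^{1+\gamma}\le\E\sum_iN^\gamma e^{(1+\gamma)\xi_i}\le\big(\E N^{1+\gamma p}\big)^{1/p}\Big(\E\sum_ie^{(1+\gamma)q\xi_i}\Big)^{1/q}.$$
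Taking $q$ close to $1$ and then $\gamma$ small proves {\bf(H2)}. If the intensity measure of the $\zeta_i$ has a density, then the non-arithmetic condition and {\bf(H3)} hold as well. For binary branching with independent Gaussian steps, $\sigma^2=2\log2$ and $a=(3\pi^2\log2)^{1/3}$.
\end{exam}

\begin{exam}\rm
Put independent Bernoulli variables of mean $p<1/2$ on the edges of the binary tree, as in \cite{Pem,GHS}. Let $\theta$ be as in the previous example, and let $v=\psi'(\theta)$ be the critical speed. The model is non-arithmetic when $v$ is irrational, which excludes only countably many $p$. In that case, Theorem \ref{t:near} shows that the probability that some infinite ray has all its running averages at least $v-\epsilon$ is equivalent, as $\epsilon\downarrow0$, to
$$R(0)e^{c_0+c_1}\exp\Big\{-\pi\sqrt{\frac{\theta v(1-v)}{2\epsilon}}\Big\}.$$
\end{exam}

\begin{exam}\rm
Let $b(t)=a_ct^{1/3}(1-k/\log^2t)$ for large $t$. We show that survival has positive probability if $k<1$, and probability zero if $k>1$.

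Put $r=\log t$ and $\lambda=\frac23a_ct^{1/3}(1+h)$. Then \eqref{e:ode} becomes
$$\frac{dh}{dr}=-\frac{h^2(3+2h)}{6(1+h)^2}-\frac k{2r^2}+\frac{3k}{r^3},\qquad h>-1.$$
At $h=1/r$ the right side equals $-(1+k+o(1))/(2r^2)$. If $k<1$, this exceeds $-1/r^2$ for large $r$. A solution started above $1/r$ then stays above it, and Theorem \ref{t:test} gives survival.

If $k>1$, a solution on a half-line is eventually decreasing. Its limit must be $0$, so it is eventually positive. But $j:=rh$ then satisfies
$$r\frac{dj}{dr}=j-(1+o(1))\frac{j^2}2-\frac k2+o(1)\le\frac{1-k}2+o(1).$$
Thus $j\to-\infty$, a contradiction, and Theorem \ref{t:test} gives extinction.
\end{exam}

\end{document}
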